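# Fluctuations of logarithmic gases in arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Central Limit Theorem for the linear statistics of the logarithmic gas on a closed manifold of any dimension, at every inverse temperature. The limit is a log-correlated Gaussian field. On spheres and tori, the theorem holds around every point and at every scale larger than the interparticle distance. To our knowledge, it is the first such result at fixed temperature in dimension three or more, where the logarithm has a longer range than the Coulomb interaction. We deduce Gaussian limits for traces of random commuting unitary matrices, number rigidity of the microscopic limits, and asymptotics for energy minimizers.

The proof builds on the transport method of Leblé and Serfaty. We replace electric fields and screening by a decomposition of the energy into scales, a trial state made of independent neutral balls, and a bootstrap on the long-range field.

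**Keywords:** log gas, Central Limit Theorem, log-correlated Gaussian field, commuting random matrices, Fekete points.

## 1. Introduction

### 1.1. Presentation of the problem

Let $M$ be a $d$-dimensional submanifold of $\mathbb R^D$, let $g(x)=-\log|x|$, and fix $\beta>0$. The logarithmic gas on $M$ is the Gibbs measure
$$
d\mathbb P_{N,\beta}=\frac{e^{-\beta\mathcal H_N}}{Z_{N,\beta}}\,dx_1\cdots dx_N,\qquad \mathcal H_N=\sum_{i<j}g(x_i-x_j)+N\sum_iV(x_i),
$$
where $dx$ is the volume on $M$. Its empirical measure converges to the equilibrium measure $\mu$, which minimizes
$$\mathcal I(\mu)=\frac12\iint g(x-y)\,d\mu(x)d\mu(y)+\int V\,d\mu$$
among probability measures. We study
$$
\mathrm{fluct}_N=\sum_i\delta_{x_i}-N\mu,\qquad \mathrm{Fluct}_N(\xi)=\int\xi\,d\,\mathrm{fluct}_N .
$$
For the classical models with $d=1,2$, the variable $\mathrm{Fluct}_N(\xi)$ has a Gaussian limit without any normalization. We show that this is true in every dimension.

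### 1.2. Notation

Balls $B(z,\rho)$ are taken in $\mathbb R^D$. We set
$$
\varepsilon=N^{-1/d},\qquad \rho_i=2^{-i},\qquad G_\rho(x)=e^{-|x|^2/\rho^2},\qquad \|\varphi\|_{m,\rho}=\max_{k\le m}\rho^k\|D^k\varphi\|_\infty .
$$
Euler's constant is $\gamma$, and $\mathrm{Ent}(\cdot|\cdot)$ is the relative entropy. The symbol $\mathbf E$ denotes expectation under $\mathbb P_{N,\beta}$. The symbol $\overline{\mathbf E}$ also averages over an independent point $z$ of law $\mu$. When $\beta=\infty$, the measure $\mathbb P_{N,\beta}$ is a Dirac mass at a minimizer of $\mathcal H_N$ and entropy terms are omitted. Constants $C$ never depend on $N$ or on the scales.

### 1.3. Assumptions

**(H1)** $M$ is smooth, compact, connected and without boundary, and $d\ge2$.

**(H2)** $\mu$ has a smooth positive density on all of $M$, also written $\mu$. Equivalently, $V+g*\mu$ is constant on $M$ for such a density.

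We speak of the *homogeneous case* when $V=0$ and the isometries of $\mathbb R^D$ that preserve $M$ act transitively on it. Then $\mu$ is uniform. Examples are the sphere $\mathbb S^d$ and the torus $(\mathbb S^1)^d\subset\mathbb C^d$.

For $\xi\in C^\infty(M)$, let $\mathcal N\xi$ be the unique smooth function such that
$$
\int_M\mathcal N\xi=0,\qquad \int_M g(x-y)\,\mathcal N\xi(y)\,dy=\xi(x)+\text{constant}.
$$
We check in Section 2.3 that $\mathcal N$ is a symmetric pseudodifferential operator with principal symbol $|k|^d/\mathsf c_d$, where $\mathsf c_d=2^{d-1}\pi^{d/2}\Gamma(d/2)$.

### 1.4. The central limit theorem

**Theorem 1.** *Assume (H1) and (H2), and let $0<\beta<\infty$.*

***Macroscopic case.*** *For $\xi\in C^\infty(M)$, $\mathrm{Fluct}_N(\xi)$ converges in law to a Gaussian variable with mean and variance*
$$
\mathrm{Mean}(\xi)=\Big(\frac1{2d}-\frac1\beta\Big)\int_M\mathcal N\xi\,\log\mu,\qquad \mathrm{Var}(\xi)=\frac1\beta\int_M\xi\,\mathcal N\xi .
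$$

***Mesoscopic case.*** *Let $\xi\in C_c^\infty(\mathbb R^D)$, and let $\ell_N\to0$ with $N^{1/d}\ell_N\to\infty$. For $z\in M$, put $\xi_{N,z}=\xi((\cdot-z)/\ell_N)$, let $\xi_z$ be the restriction of $\xi$ to $T_zM$, and put*
$$
\mathrm{Var}_z(\xi)=\frac1{\beta\mathsf c_d}\int_{T_zM}|k|^d\,|\hat\xi_z(k)|^2\frac{dk}{(2\pi)^d}.
$$
*Then, for every real $t$,*
$$
\int_M\Big|\mathbf E\,e^{it\,\mathrm{Fluct}_N(\xi_{N,z})}-e^{-t^2\mathrm{Var}_z(\xi)/2}\Big|\,d\mu(z)\longrightarrow0 .
$$
*In the homogeneous case, $\mathrm{Fluct}_N(\xi_{N,z})$ converges in law, for every $z$, to the centered Gaussian of variance $\mathrm{Var}_z(\xi)$.*

By linearity in $\xi$, the convergence holds jointly for finitely many test functions. Thus the potential $g*\mathrm{fluct}_N$, modulo constants, converges in finite-dimensional distributions to a Gaussian field with covariance $g/\beta$.

### 1.5. Comments on the assumptions

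- There is no restriction on $\beta$. We do not assume uniqueness of the microscopic limit or absence of phase transitions.
- Assumption (H2) excludes an edge. We make no claim about equilibrium measures with a free boundary.
- For $d=2$, putting $\mathcal N=-\Delta/2\pi$ gives the interior formulas of [LS18].

### 1.6. Additional results

Equip the set of commuting $d$-tuples of unitary $N\times N$ matrices with its normalized Hilbert–Schmidt volume. Let $I_k$ be the modified Bessel functions.

**Corollary 1.1 (Commuting unitary matrices).** *For indices $k\in\mathbb Z^d\setminus\{0\}$ that are distinct up to sign, the traces $\mathrm{Tr}(U_1^{k_1}\cdots U_d^{k_d})$ converge jointly in law to independent centered circular complex Gaussians, with variances*
$$
\Big(\int_0^\infty\prod_{a=1}^de^{-t}I_{k_a}(t)\,\frac{dt}t\Big)^{-1}.
$$

For $d=1$ this expression equals $|k|$, as in the theorem of Diaconis and Shahshahani [DS].

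**Corollary 1.2 (Number rigidity).** *In the homogeneous case, let $X$ be any limit in law of the point processes $\{(N\mu)^{1/d}\exp_z^{-1}(x_i)\}$. The number of points of $X$ in a bounded Borel set is almost surely determined by the points outside it.*

**Theorem 2 (Energy minimizers).** *Assume (H1) and (H2). For minimizers of $\mathcal H_N$ and $\xi\in C^\infty(M)$,*
$$
\mathrm{Fluct}_N(\xi)\longrightarrow\frac1{2d}\int_M\mathcal N\xi\,\log\mu .
$$
*Moreover, there is a constant $w_d$, depending only on $d$, such that*
$$
\min\mathcal H_N=N^2\mathcal I(\mu)-\frac{N\log N}{2d}+N\Big(w_d-\frac1{2d}\int\mu\log\mu\Big)+o(N).
$$
*For $d=8,24$, we have $2w_d=\zeta_\Lambda'(0)$, where $\Lambda$ is the $E_8$ or Leech lattice of covolume one and $\zeta_\Lambda(s)=\sum_{u\in\Lambda\setminus0}|u|^{-s}$.*

On $\mathbb S^8$ and $\mathbb S^{24}$, this is the term of order $N$ conjectured by Brauchart, Hardin and Saff [BHS].

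### 1.7. Motivation and existing literature

In dimension one, the Central Limit Theorem at general $\beta$ goes back to Johansson [J]. In the plane, it was proved for $\beta=2$ in [RV, AHM], and for all $\beta$ by Leblé and Serfaty [LS18] and by Bauerschmidt, Bourgade, Nikula and Yau [BBNY]. Serfaty [S] reached all scales above the microscopic one in the plane, and obtained a conditional result for Coulomb gases in higher dimension.

For Riesz interactions $|x|^{-s}$, Boursier [B] treated the circle. Peilen and Serfaty [PS] studied $d-2<s<d$ and proved a Central Limit Theorem for small $s$ in dimensions one and two. They leave aside the sub-Coulombic range $s<d-2$, which contains the logarithm when $d\ge3$. In that range, the local electric formulation used in [LS18, S, PS] is not available.

Hess-Childs, Rosenzweig and Serfaty [HRS] bounded the derivative of the energy along a transport for all Riesz interactions. For the logarithm, their estimate shows that this derivative is $O(N)$, while Theorem 1 requires its value up to $o(N)$. The Gaussian fluctuations in [DGR] concern the mean-field temperature $\beta\sim1/N$.

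Higher-dimensional log gases describe the joint spectra of commuting matrices; see [M] for the Hermitian case. Their ground states on spheres are the logarithmic Fekete points. The term of order $N$ in the minimal energy was obtained on $\mathbb S^2$ in [BS]. For $d-2\le s<d$, the link with universal optimality was made in [PeS].

### 1.8. Open questions

Our argument gives no rate of convergence. It would also be desirable to allow an edge, and to remove the average over $z$ in the inhomogeneous mesoscopic case.

### 1.9. Outline of the proof and the paper

The main idea comes from [LS18]. One changes variables by a transport that produces the linear statistic. The remaining term, called the anisotropy, is small because the free energy is insensitive to volume-preserving deformations.

Section 2 decomposes the energy into scales, in the spirit of [HRS]. It also states that the microscopic limits minimize a free energy, in the framework of [LS17]. Section 3 deforms these minimizers by linear maps and identifies the anisotropy.

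When $d\ge3$, the energy does not control the field that distant charges create in a small region. Section 4 bounds this field by applying the change of variables at all larger scales. We then solve a differential equation for the characteristic function, a device related to [LLW, LZ]. Section 5 proves the additional results.

Appendix A establishes the variational principle without screening. It combines ball packings [LL], independent cells with a prescribed mean density [LLS], and a choice of volumes with small number variance [L].

## 2. Preliminaries

### 2.1. The next-order energy

By (H2), $\mathcal H_N=N^2\mathcal I(\mu)+F_N$, where
$$
F_N=\frac12\iint_{x\ne y}g(x-y)\,d\,\mathrm{fluct}_N(x)\,d\,\mathrm{fluct}_N(y).
$$
We use the identity
$$
g(x)=\int_0^\infty\big(G_\rho(x)-e^{-1/\rho^2}\big)\frac{d\rho}\rho. \tag{2.1}
$$
For a signed measure $\nu$, let $Q_\rho(\nu)=\iint G_\rho(x-y)\,d\nu(x)d\nu(y)\ge0$, with the diagonal included. Define
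$$
e_N(r)=\frac{Q_{r\varepsilon}(\mathrm{fluct}_N)}N,\qquad \bar e_N(r)=\frac1r\int_0^re_N(s)\,ds,\qquad p_N(r)=\frac1N\sum_{i\ne j}G_{r\varepsilon}(x_i-x_j).
$$
Expanding the square gives
$$
|e_N(r)-1-p_N(r)|\le Cr^d.\tag{2.2}
$$
The off-diagonal mass of $\mathrm{fluct}_N^{\otimes2}$ is $-N$, and $\int_0^\infty(1-e^{-1/\rho^2}-\mathbf 1_{\rho\le1})\,d\rho/\rho=\gamma/2$. Hence
$$
F_N=NW_N-\frac{N\log N}{2d}-\frac{\gamma N}4,\qquad W_N=\frac12\int_0^\infty\big(e_N(r)-\mathbf 1_{r\le1}\big)\frac{dr}r.\tag{2.3}
$$
The integrand in $W_N$ is at least $-Cr^d\mathbf 1_{r\le1}$.

### 2.2. The energy controls the fluctuations

Fix a smooth cutoff $\chi$, equal to $1$ on $B(0,4)$ and supported in $B(0,5)$. Put $\sigma=D+2$. Let $f_{z,\rho}$ be the image of $\mathrm{fluct}_N$ under $x\mapsto(x-z)/\rho$, and set
$$
Y(z,\rho)=\|\chi f_{z,\rho}\|_{H^{-\sigma}(\mathbb R^D)},\qquad Y^*(z,\rho)=\|\chi f_{z,\rho}\|_{H^{-\sigma^*}(\mathbb R^D)} .
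$$
The integer $\sigma^*\ge\sigma$ is fixed in Section 4. For $\varphi$ supported in $B(z,4\rho)$,
$$
|\mathrm{Fluct}_N(\varphi)|\le C\,Y(z,\rho)\|\varphi\|_{\sigma,\rho},\tag{2.4}
$$
and the same holds with $Y^*$ and $\sigma^*$.

**Lemma 2.1.** *For every positive measure $\nu$,*
$$
\int Y(z,\rho)^2d\nu(z)\le C\sup_x\nu(B(x,\rho))\;N\bar e_N(\rho/\varepsilon).
$$

*Proof.* In $\mathbb R^D$ we have
$$
\int_0^1\hat G_s(k)\,ds\ge c(1+|k|)^{-D-1}.\tag{2.5}
$$
Therefore $\|f_{0,\rho}\|^2_{H^{-\sigma}}\le CN\bar e_N(\rho/\varepsilon)$. By the Leibniz rule and the Cauchy–Schwarz inequality,
$$
\Big\|\int\chi(\cdot-z/\rho)\varphi_z\,d\nu(z)\Big\|_{H^\sigma}^2\le C\sup_x\nu(B(x,\rho))\int\|\varphi_z\|_{H^\sigma}^2d\nu(z)
$$
for any family $(\varphi_z)$. The claim follows by duality. ∎

### 2.3. The transport

The operator $\mathcal G$ on $M$ with kernel $g(x-y)$ is pseudodifferential, with principal symbol $\mathsf c_d|k|^{-d}$. By (2.1), it is strictly positive on functions of mean zero. Let $\Pi$ be the orthogonal projection onto those functions. Then $\Pi\mathcal G\Pi+(1-\Pi)$ is elliptic, self-adjoint and injective, so it has a pseudodifferential inverse [H, Chapters 18–19]. Composing this inverse with $\Pi$ gives $\mathcal N$.

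Define the tangent vector field
$$
\psi[\xi]=\mu^{-1}\nabla(-\Delta_M)^{-1}\mathcal N\xi .
$$
It solves $\operatorname{div}(\mu\psi)=-\mathcal N\xi$, so integration by parts gives
$$
\int\psi\cdot\nabla\xi\,d\mu=\beta\,\mathrm{Var}(\xi),\qquad \int\operatorname{div}\psi\,d\mu=-\int\mathcal N\xi\,\log\mu.\tag{2.6}
$$

When estimating transports and anisotropies, we assume $\operatorname{diam}M\le1/2$. A dilation reduces all statements about linear statistics to this case.

A smooth field $\psi:\mathbb R^D\to\mathbb R^D$ is called *admissible at $(z,\lambda)$* if it is supported in $B(z,\lambda)$, tangent to $M$ along $M$, and satisfies $\|\psi\|_{2\sigma,\lambda}\le\lambda^{1-d}$.

**Lemma 2.2.** *There is an integer $m>\sigma$ with the following property. If $z\in M$, $j\ge0$, $\varphi$ is supported in $B(z,5\rho_j)$ and $\|\varphi\|_{m,\rho_j}\le1$, then on $M$*
$$
\psi[\varphi]=C\sum_{i=0}^j(\rho_j/\rho_i)^d\,\psi_i,
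$$
*where $\psi_i$ is admissible at $(z,\rho_i)$.*

*Proof.* The map $\varphi\mapsto\psi[\varphi]$ is pseudodifferential of order $d-1$. Its symbol bounds give $|\nabla^k\psi|\le C\rho_j^{1-d-k}$ for $k\le2\sigma$, provided $m$ is large. The $k$-th derivatives of its kernel are $O(|x-y|^{1-2d-k})$ [St, Chapter VI]. Together these yield
$$
|\nabla^k\psi(x)|\le C\rho_j^d\,(\rho_j+|x-z|)^{1-2d-k}.
$$
Cut $\psi$ with a dyadic partition of unity centered at $z$. Extend the $i$-th piece by the nearest-point projection, with a cutoff at distance $c\rho_i$ from $M$. ∎

### 2.4. The free energy of stationary processes

Let $\mathcal P$ be the class of stationary point processes on $\mathbb R^d$ with intensity one and locally finite second moments. For $P\in\mathcal P$, let $\alpha_P$ be the reduced second factorial moment measure, and let $c_P=\delta_0+\alpha_P-du$ be the covariance measure. The spectral measure $S_P\ge0$ is defined by $\int f\,dc_P=\int\hat f\,dS_P$. Set
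$$
p_P(r)=\int G_r\,d\alpha_P,\qquad e_P(r)=\int G_r\,dc_P=1+p_P(r)-\pi^{d/2}r^d\ge0,
$$
$$
\mathcal W(P)=\frac12\int_0^\infty\big(e_P(r)-\mathbf 1_{r\le1}\big)\frac{dr}r .
$$
If $\mathcal W(P)<\infty$, then $P$ is simple and $S_P(\{0\})=0$. In particular, its density is almost surely one, and conditioning on an invariant event keeps it in $\mathcal P$.

Let $\mathsf{ent}(P)$ be the specific relative entropy with respect to the Poisson process of intensity one [GZ]. It is affine. By superadditivity, it is the limit of the relative entropy per unit volume along the dilates of any convex body. It is therefore invariant under linear maps of determinant one. We define
$$
\mathcal F_\beta=\mathcal W+\beta^{-1}\mathsf{ent},\qquad f_\beta=\inf_{\mathcal P}\mathcal F_\beta .
$$

### 2.5. Expansion of the partition function

Cover $M$, up to a null set, by finitely many disjoint open patches with piecewise smooth boundaries. We require each patch to have a chart $\kappa$, smooth up to the boundary, that sends $\mu$ to Lebesgue measure. Such charts are obtained by reparametrizing one coordinate.

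For $x$ in a patch, polar decomposition gives $D\kappa^{-1}(\kappa(x))=\mu(x)^{-1/d}O_xL_x$, where $O_x:\mathbb R^d\to T_xM$ is an isometry and $\det L_x=1$. Put
$$
\kappa_x=L_x(\kappa-\kappa(x)),\qquad r_x=r\mu(x)^{1/d}.
$$
Let $X_N^x$ consist of the points $u_i=N^{1/d}\kappa_x(x_i)$, for $x_i$ in the patch of $x$. Uniformly for bounded $u_i,u_j$,
$$
G_{r\varepsilon}(x_i-x_j)=G_{r_x}(u_i-u_j)+o(1).
$$
Fix a smooth, compactly supported probability density $\theta$ on $\mathbb R^d$, and put $\theta_L=L^{-d}\theta(\cdot/L)$. For fixed $L$ and each particle,
$$
N\int\theta_L(u_i)\,d\mu(x)\le1+o(1),\tag{2.7}
$$
with equality unless $x_i$ is within $O(\varepsilon)$ of a patch boundary.

**Proposition 2.3.** *Let $0<\beta\le\infty$. Then $f_\beta$ is finite, and*
$$
-\frac1\beta\log Z_{N,\beta}=N^2\mathcal I(\mu)-\frac{N\log N}{2d}+N\Big(f_\beta-\frac\gamma4+\Big(\frac1\beta-\frac1{2d}\Big)\int\mu\log\mu\Big)+o(N),
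$$
*where the left side means $\min\mathcal H_N$ if $\beta=\infty$. Every subsequence has a further subsequence along which:*

1. *The law of $(x,X_N^x)$ under $\mu\otimes\mathbb P_{N,\beta}$ converges to $d\mu(x)\,dP_x(X)$, where $P_x$ minimizes $\mathcal F_\beta$ for almost every $x$.*
2. *With $e(r)=\int e_{P_x}(r_x)\,d\mu(x)$, the difference $\mathbf E\,e_N-e$ tends to zero in $L^1(dr/r)$ and almost everywhere.*

The proof is in Appendix A. From now on we work along such a subsequence. This suffices because the limits we find do not depend on it.

We have $\int_R^\infty\bar e_N\,dr/r=\int_0^\infty e_N(s)\,ds/\max(R,s)$. The second assertion and (2.2) therefore imply
$$
\lim_{R\to\infty}\limsup_N\mathbf E\Big[\int_0^{1/R}p_N\frac{dr}r+\int_R^\infty\bar e_N\frac{dr}r\Big]=0.\tag{2.8}
$$
They also give $\mathbf E\,\bar e_N(r)\le C$ for $r\ge1$. By Lemma 2.1,
$$
\overline{\mathbf E}\,Y(z,\rho)^2\le CN\rho^d\qquad(\varepsilon\le\rho\le1).\tag{2.9}
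$$

## 3. The anisotropy

### 3.1. Energy comparison along a transport

Moving both the particles and $\mu$ along the flow of a tangent field $\psi$ changes $F_N$ at the rate
$$
\mathsf A[\psi]=\frac12\iint_{x\ne y}(\psi(x)-\psi(y))\cdot\nabla g(x-y)\,d\,\mathrm{fluct}_N^{\otimes2}.
$$
By (2.1), $\mathsf A=\int_0^\infty\mathsf A_\rho\,d\rho/\rho$, where
$$
\mathsf A_\rho[\psi]=\frac12\iint K_\rho\,d\,\mathrm{fluct}_N^{\otimes2},\qquad K_\rho(x,y)=(\psi(x)-\psi(y))\cdot\nabla G_\rho(x-y).
$$
We write $\mathsf A_{\le\lambda}$ and $\mathsf A_{>\lambda}$ for the integrals over $\rho\le\lambda$ and $\rho>\lambda$. All families indexed by $z$ are assumed measurable.

**Lemma 3.1.** *Let $\lambda=\rho_j$, and let $\psi_z$ be admissible at $(z,\lambda)$ for each $z\in M$. If $r\varepsilon\le\lambda$, then*
$$
\frac1N\int|\mathsf A_{r\varepsilon}[\psi_z]|\,d\mu(z)\le C\min\big(\bar e_N(r),\ p_N(2r)+r^d\big).\tag{3.1}
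$$
*For each $z$,*
$$
\frac1N|\mathsf A_{>\lambda}[\psi_z]|\le C\,\frac{Y(z,\lambda)}{N\lambda^d}\sum_{i\le j}\frac\lambda{\rho_i}Y^*(z,\rho_i).\tag{3.2}
$$

*Proof.* Let $\rho=r\varepsilon\le\lambda$. The kernel $K_\rho$ vanishes on the diagonal, and also when neither $x$ nor $y$ lies in $B(z,\lambda)$. It satisfies
$$
|D^kK_\rho(x,y)|\le C\lambda^{-d}\rho^{-k}G_{2\rho}(x-y)\qquad(k\le2\sigma).
$$
Taking $k=0$ and integrating in $z$ gives the second bound in (3.1).

For the first, take a partition of unity near $M$, subordinate to balls $B(a,2\rho)$ whose centers form a maximal $\rho$-separated subset of $M$. Applying (2.4) in each variable gives
$$
|\mathsf A_\rho|\le C\lambda^{-d}\sum_{a,b}\mathbf 1_{|a-z|\le3\lambda}\,e^{-c|a-b|^2/\rho^2}\,Y(a,\rho)Y(b,\rho).
$$
Its integral in $z$ is at most $C\sum_aY(a,\rho)^2$, which Lemma 2.1 bounds.

Now let $\rho>\lambda$. By antisymmetry,
$$\mathsf A_\rho=\mathrm{Fluct}_N\big(\psi_z\cdot\nabla(G_\rho*\mathrm{fluct}_N)\big).$$
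For $\rho\le1$, split the Gaussian into a central ball and dyadic annuli around $z$, and use the starred version of (2.4). On $B(z,\lambda)$ this gives, for $k\le\sigma$,
$$
|D^{k+1}(G_\rho*\mathrm{fluct}_N)|\le C\rho^{-k-1}\sum_{\rho\le\rho_i\le1}(\rho/\rho_i)^2\,Y^*(z,\rho_i).
$$
For $\rho>1$, the corresponding bound is $C\rho^{-2}Y^*(z,1)$. Apply (2.4) at scale $\lambda$ and integrate in $\rho$ to obtain (3.2). ∎

### 3.2. Minimizers are isotropic

For $P\in\mathcal P$ with $\mathcal W(P)<\infty$, define the symmetric matrix
$$
\tau_P(r)=\int u\otimes\nabla G_r(u)\,dc_P(u).
$$
We have $|u||\nabla G_r|\le CG_{2r}\mathbf 1_{u\ne0}$, and the Fourier transform of $u\otimes\nabla G_r$ is bounded by $C\hat G_{r/2}$. Hence
$$
|\tau_P(r)|\le C\min\big(p_P(2r)+r^d,\ e_P(r/2)\big),\tag{3.3}
$$
which is integrable against $dr/r$.

**Lemma 3.2.** *If $P$ minimizes $\mathcal F_\beta$, then $\int_0^\infty\tau_P(r)\,dr/r=\mathrm{Id}/d$. The same holds for $P(\cdot|B)$, whenever $B$ is a translation-invariant event of positive probability.*

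*Proof.* Let $A$ be a trace-free matrix, and let $P^t$ be the image of $P$ under $e^{tA}$. Then $P^t\in\mathcal P$, $\mathsf{ent}(P^t)=\mathsf{ent}(P)$, and
$$
e_{P^t}(r)=\int G_r(e^{tA}u)\,dc_P(u).
$$
For small $t$, the $t$-derivative of this expression is bounded by the right side of (3.3). Differentiating $\mathcal W(P^t)$ at its minimum $t=0$ gives $A:\int\tau_P\,dr/r=0$. So the integral is a multiple of the identity.

Since $u\cdot\nabla G_r=-r\partial_rG_r$, its trace is $e_P(0^+)-e_P(\infty)$. Both limits exist by (3.3). They equal $1$ and $0$ because $\mathcal W(P)$ is finite.

Finally, $\mathcal F_\beta$ is affine, so $P(\cdot|B)$ is also a minimizer. ∎

### 3.3. Smallness of the anisotropy

**Proposition 3.3.** *Let $0<\beta\le\infty$. Let $\lambda\le1$ be dyadic with $\lambda/\varepsilon\to\infty$, and let $\psi_z$ be admissible at $(z,\lambda)$ for each $z$. Then*
$$
\overline{\mathbf E}\,\Big|\frac1N\mathsf A_{\le\lambda}[\psi_z]-\frac1{2d}\int\operatorname{div}\psi_z\,d\mu\Big|\longrightarrow0 .
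$$

Both $\lambda$ and the fields may depend arbitrarily on $N$. The convergence is thus uniform over the fields and over $\lambda\ge\lambda_N$, for any $\lambda_N\gg\varepsilon$.

*Proof.* **Step 1** (Removing the extreme scales). By (3.1) and (2.8), the scales $r\notin[1/R,R]$ contribute an error that vanishes as $N\to\infty$ and then $R\to\infty$. Fix $R$.

In the next two steps, $o(1)$ is understood in $L^1(\overline{\mathbf E})$. We repeatedly use
$$
\int\lambda^{-d}\mathbf 1_{|x-z|\le2\lambda}\,d\mu(z)\le C.\tag{3.4}
$$

**Step 2** (Freezing the coefficients). For $r\in[1/R,R]$, put $b(x)=N\int K_{r\varepsilon}(x,y)\,d\mu(y)$. Then
$$
\frac{\mathsf A_{r\varepsilon}}N=\frac1{2N}\sum_{i\ne j}K_{r\varepsilon}(x_i,x_j)-\frac1N\sum_ib(x_i)+\frac12\int b\,d\mu .
$$
Replace $\psi_z(x)-\psi_z(y)$ by $D\psi_z(x)(x-y)$. By (3.4) and the bound $\mathbf E\,p_N(2R)\le C_R$, this costs $O(\varepsilon/\lambda)$.

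Since $\int u\otimes\nabla G_r\,du=-\pi^{d/2}r^d\,\mathrm{Id}$, we may also replace $b(x)$ by $-\pi^{d/2}r_x^d\operatorname{div}\psi_z(x)$. By (2.4) and (2.9), the empirical average of this function differs from its $\mu$-average by $O((N\lambda^d)^{-1/2})$. Therefore
$$
\frac{\mathsf A_{r\varepsilon}}N=\frac1{2N}\sum_{i\ne j}D\psi_z(x_i)(x_i-x_j)\cdot\nabla G_{r\varepsilon}(x_i-x_j)+\frac12\int\pi^{d/2}r_x^d\operatorname{div}\psi_z\,d\mu+o(1).\tag{3.5}
$$

**Step 3** (Passing to the microscopic limit). For a configuration $X$ in $\mathbb R^d$, define
$$
T_{R,L}(x,X)=\int_{1/R}^R\Big(\sum_{u\ne v\in X}\theta_L(u)\,(u-v)\otimes\nabla G_{r_x}(u-v)+\pi^{d/2}r_x^d\,\mathrm{Id}\Big)\frac{dr}r .
$$
Choose $r'>2R$ such that $\mathbf E\,e_N(r')\to e(r')$. Then Fatou's inequality (A.4) below is an equality at $r'$. This has two consequences.

- Pairs at distance greater than $K\varepsilon$, or with a point within $K\varepsilon$ of a patch boundary, contribute negligibly to $\mathbf E\,p_N(r')$ as $N\to\infty$ and then $K\to\infty$.
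- For fixed $K$, the variables $\sum_{u\ne v\in X_N^x}\theta_L(u)\mathbf 1_{|u-v|\le K}$ are uniformly integrable. Indeed, they are dominated by nonnegative local pair sums that converge both in law and in expectation.

The pair kernel in (3.5) is dominated by $C_R\lambda^{-d}G_{r'\varepsilon}$, so we may truncate it continuously at distance $K\varepsilon$. Insert (2.7), replace $D\psi_z(x_i)$ by $D\psi_z(x)$, and express $x_i-x_j$ in the chart $\kappa_x$. Each of these operations costs $o(1)$.

After integration in $r$, the right side of (3.5) becomes
$$
\frac12\int\big(O_x^{\mathsf T}D\psi_z(x)O_x\big):T_{R,L}(x,X_N^x)\,d\mu(x)+o(1),
$$
with the truncated kernel. The matrix in parentheses has trace $\operatorname{div}\psi_z(x)$. Use (3.4), then let $N\to\infty$ and $K\to\infty$. We obtain
$$
\limsup_N\overline{\mathbf E}\,\Big|\int_{1/R}^R\frac{\mathsf A_{r\varepsilon}}N\frac{dr}r-\frac1{2d}\int\operatorname{div}\psi_z\,d\mu\Big|\le C\int\mathbf E_{P_x}\Big|T_{R,L}-\frac{\mathrm{Id}}d\Big|\,d\mu(x),\tag{3.6}
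$$
where $C$ is independent of $R$ and $L$.

**Step 4** (Conclusion). By the mean ergodic theorem, $T_{R,L}$ converges in $L^1(P_x)$, as $L\to\infty$, to a translation-invariant matrix $T_R$. Its conditional mean on an invariant event $B$ is $\int_{1/R}^R\tau_{P_x(\cdot|B)}(r_x)\,dr/r$.

Take for $B$ the events on which a given entry of $T_R-\mathrm{Id}/d$ has a given sign. Lemma 3.2 and (3.3) give
$$
\mathbf E_{P_x}\Big|T_R-\frac{\mathrm{Id}}d\Big|\le C\int_0^{1/R}\big(p_{P_x}(2r_x)+r^d\big)\frac{dr}r+C\int_R^\infty e_{P_x}(r_x/2)\frac{dr}r .
$$
Since $\mathcal W(P_x)$ is $\mu$-integrable, dominated convergence applies. The right side of (3.6) therefore vanishes as $L\to\infty$ and then $R\to\infty$. ∎

## 4. Study of the characteristic function and conclusion

### 4.1. The change of variables

Let $\psi=\psi[\varphi]$ and $\partial_\psi=\sum_i\psi(x_i)\cdot\nabla_{x_i}$. Moving $\mu$ alone along $\psi$ changes its density at the rate $\mathcal N\varphi$. It therefore changes $F_N$ at the rate $-N\,\mathrm{Fluct}_N(\varphi)$. Consequently
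$$
\partial_\psi F_N=\mathsf A[\psi]+N\,\mathrm{Fluct}_N(\varphi).\tag{4.1}
$$

Let $\beta<\infty$, and let $\Phi$ be a $C^1$ function on $M^N$. In $\int\Phi e^{-\beta F_N}$, change variables by the flow of $\psi$ and differentiate at time zero. This is legitimate because (4.1) is bounded for fixed $N$. Using (2.6), we find
$$
\mathbf E\big[\Phi\,(\mathrm{Fluct}_N(\varphi)-\mathrm{Mean}(\varphi))\big]=\frac{\mathbf E[\partial_\psi\Phi]}{\beta N}+\mathbf E[\Phi\,\mathsf{Error}(\varphi)],\tag{4.2}
$$
where
$$
\mathsf{Error}(\varphi)=\frac{\mathrm{Fluct}_N(\operatorname{div}\psi)}{\beta N}-\frac{\mathsf A[\psi]}N+\frac1{2d}\int\operatorname{div}\psi\,d\mu .
$$

### 4.2. Control of the long-range field

We take $m$ from Lemma 2.2 and fix $\sigma^*=m+D+1$. The integer $m$ does not depend on $\sigma^*$.

**Proposition 4.1.** *Let $J=J_N\ge0$ satisfy $N\rho_J^d\to\infty$. For $z\in M$, let $\xi^z$ be real, smooth and supported in $B(z,\rho_J)$, with $\|\xi^z\|_{m,\rho_J}\le C$. Then, for every $t$,*
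$$
\int\Big|\mathbf E\,e^{it\,\mathrm{Fluct}_N(\xi^z)}-e^{it\,\mathrm{Mean}(\xi^z)-t^2\mathrm{Var}(\xi^z)/2}\Big|\,d\mu(z)\longrightarrow0 .
$$

*Proof.* Write $n_i=N\rho_i^d$, $Y_i=Y(z,\rho_i)$, $Y_i^*=Y^*(z,\rho_i)$ and $\eta=n_J^{-1/4}$.

**Step 1** (A cutoff). Choose a smooth $\vartheta:\mathbb R_+\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Set
$$
\Theta=\vartheta\Big(\sum_{i=0}^J\frac{Y_i^2}{\eta^2n_i^2}\Big).
$$
By (2.9), $\overline{\mathbf E}(1-\Theta)\le C/(\eta^2n_J)\to0$.

On the support of $\Theta$ we have $Y_i\le\eta n_i$ for all $i\le J$. By (2.4), each ball $B(z,5\rho_i)$ then contains at most $Cn_i$ particles.

Since $\sigma>D/2+1$, the map $x\mapsto\delta_x$ is $C^1$ into $H^{-\sigma}$. If $\psi$ is admissible at $(z,\rho_j)$ with $j\le J$, then on the support of $\Theta$
$$
|\partial_\psi Y_i^2|\le CY_i\,\rho_i^{-1}\rho_j^{1-d}\,N\min(\rho_i,\rho_j)^d\le CNY_i .
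$$
It follows that
$$
|\partial_\psi\Theta|\le\frac{CN}{\eta n_J}=o(N).\tag{4.3}
$$

**Step 2** (The bootstrap). Set $y=\max_{i\le J}\overline{\mathbf E}[\Theta Y_i^*]$, which is finite.

Let $j\le J$. Let $\varphi$, which may depend on $z$, be real and satisfy the hypotheses of Lemma 2.2. Decompose $\psi[\varphi]$ as in that lemma. The coefficients have a bounded sum, so (4.3) holds for $\psi[\varphi]$, and $|\mathrm{Mean}(\varphi)|\le C$.

For each piece $\psi_i$, Proposition 3.3 handles $\mathsf A_{\le\rho_i}$, inequality (3.2) handles $\mathsf A_{>\rho_i}$, and (2.4) handles $\mathrm{Fluct}_N(\operatorname{div}\psi_i)$. We obtain, uniformly in $j$ and $\varphi$,
$$
\overline{\mathbf E}\big[\Theta\,|\mathsf{Error}(\varphi)|\big]\le o(1)+C\eta(1+y).\tag{4.4}
$$

Apply (4.2) with $\Phi=\Theta\,s(\mathrm{Fluct}_N(\varphi))$, where $s(u)=u/\sqrt{1+u^2}$. The particle count from Step 1 gives $|\partial_\psi\mathrm{Fluct}_N(\varphi)|\le CN$ on the support of $\Theta$. Since $|u|\le1+us(u)$,
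$$
\overline{\mathbf E}\big[\Theta\,|\mathrm{Fluct}_N(\varphi)|\big]\le C(1+\eta y).\tag{4.5}
$$

Now expand $\chi f_{z,\rho_j}$ in a Fourier series on a cube of side $20$. With
$$
\varphi_k(x)=\chi\Big(\frac{x-z}{\rho_j}\Big)\exp\Big(\frac{i\pi k\cdot(x-z)}{10\rho_j}\Big),
$$
we have
$$
Y_j^*\le C\sum_{k\in\mathbb Z^D}(1+|k|)^{-\sigma^*}|\mathrm{Fluct}_N(\varphi_k)|,\qquad \|\varphi_k\|_{m,\rho_j}\le C(1+|k|)^m .
$$
Apply (4.5) to the normalized real and imaginary parts of $\varphi_k$. Our choice of $\sigma^*$ makes the series converge, and yields $y\le C(1+\eta y)$.

Since $\eta\to0$, we conclude that $y\le C$. The right side of (4.4) therefore tends to zero.

**Step 3** (The differential equation). Put $h_z(t)=\mathbf E[\Theta e^{it\,\mathrm{Fluct}_N(\xi^z)}]$ and $\psi=\psi[\xi^z]$. By (2.6) and (2.4), on the support of $\Theta$,
$$
\frac{\partial_\psi\mathrm{Fluct}_N(\xi^z)}{\beta N}=\mathrm{Var}(\xi^z)+\frac{\mathrm{Fluct}_N(\psi\cdot\nabla\xi^z)}{\beta N}=\mathrm{Var}(\xi^z)+O(\eta).
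$$
Use (4.2) with $\Phi=\Theta e^{it\,\mathrm{Fluct}_N(\xi^z)}$, together with (4.3) and (4.4). This gives
$$
\big|h_z'(t)-\big(i\,\mathrm{Mean}(\xi^z)-t\,\mathrm{Var}(\xi^z)\big)h_z(t)\big|\le(1+|t|)\,\delta_N(z),\qquad \int\delta_N\,d\mu\to0 .
$$
The means and variances are uniformly bounded, and $h_z(0)=\mathbf E\,\Theta$. Gronwall's lemma and Step 1 finish the proof. ∎

### 4.3. Conclusion: proof of Theorem 1

In the macroscopic case, apply Proposition 4.1 with $J=0$. Take for every $\xi^z$ the same extension of $\xi$, supported close to $M$.

In the mesoscopic case, take $\xi^z=\xi_{N,z}$, and choose $\rho_J$ comparable to $\ell_N$ so that the support condition holds. By symmetry of $\mathcal N$,
$$
\mathrm{Mean}(\xi_{N,z})=\Big(\frac1{2d}-\frac1\beta\Big)\int\xi_{N,z}\,\mathcal N\log\mu=O(\ell_N^d).
$$
Rescaling in a chart leaves only the principal symbol of $\mathcal N$ in the limit. Thus $\mathrm{Var}(\xi_{N,z})\to\mathrm{Var}_z(\xi)$, which proves the averaged statement.

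In the homogeneous case, fix $z_0$. Choose, measurably in $z$, an isometry $R_z$ preserving $M$ with $R_zz_0=z$. Apply Proposition 4.1 to $\xi^z=\xi_{N,z_0}\circ R_z^{-1}$. The integrand there is independent of $z$, so it tends to zero at $z_0$. ∎

## 5. Proofs of the additional results

### 5.1. Commuting matrices: proof of Corollary 1.1

Write $U_a=W\,\mathrm{diag}(x_1^a,\dots,x_N^a)\,W^*$, with $W$ unitary and $x_i\in(\mathbb S^1)^d$. Tuples with a repeated joint eigenvalue form a set of lower dimension.

Variations of the $x_i$ are orthogonal to variations of $W$. An off-diagonal entry $\Omega_{ij}$ of $W^*dW$ changes the corresponding entries of the tuple by $\Omega_{ij}(x_j-x_i)$. These complex directions are mutually orthogonal, so the Jacobian is proportional to $\prod_{i<j}|x_i-x_j|^2$. The joint eigenvalues thus form the homogeneous gas with $\beta=2$.

By (2.1) and the identity $e^{t\cos\phi}=\sum_kI_k(t)e^{ik\phi}$, the $k$-th Fourier coefficient of $g$ on the torus is
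$$
\hat g(k)=\frac12\int_0^\infty\prod_ae^{-t}I_{k_a}(t)\,\frac{dt}t .
$$
The traces are the linear statistics of the characters. Theorem 1 gives independent Gaussian limits with variances $1/(2\hat g(k))$. ∎

### 5.2. Rigidity: proof of Corollary 1.2

Theorem 1 allows $N^{1/d}\ell_N$ to diverge arbitrarily slowly. A diagonal argument therefore shows that, for $\xi\in C_c^\infty(\mathbb R^d)$,
$$
\sum_{u\in X}\xi(u/L)-L^d\int\xi
$$
converges in law, as $L\to\infty$, to a centered Gaussian of variance proportional to $\int|k|^d|\hat\xi|^2$.

This variance is invariant under dilations. Averaging many widely separated dilates of a bump function gives functions $\xi$, equal to $1$ near the origin, whose variance is arbitrarily small.

As in [GP], the number of points in a bounded set $B$ is then a limit in probability of variables $L^d\int\xi-\sum_{u\in X\setminus B}\xi(u/L)$. These depend only on the points outside $B$. ∎

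### 5.3. Minimizers: proof of Theorem 2

At a minimizer, (4.1) vanishes, so $\mathrm{Fluct}_N(\xi)=-\mathsf A[\psi[\xi]]/N$. By (3.2) and Lemma 2.1,
$$
|\mathsf A_{>1}|/N\le C\bar e_N(1/\varepsilon).
$$
This tends to zero by (2.8), since $r\bar e_N(r)$ is nondecreasing. Proposition 3.3 with $\lambda=1$, together with (2.6), proves the first assertion. The energy expansion is Proposition 2.3, with $w_d=f_\infty-\gamma/4$.

Let $d=8$ or $24$. The theorem of [CKMRV] states that every configuration $X$ of density one satisfies, for all $r>0$,
$$
\liminf_{L\to\infty}\frac1{\#(X\cap B_L)}\sum_{u\ne v\in X\cap B_L}G_r(u-v)\ge\sum_{u\in\Lambda\setminus0}G_r(u).
$$
By Fatou's lemma, every $P$ of finite energy satisfies $e_P\ge e_\Lambda$, where $\Lambda$ is translated uniformly at random. Hence $f_\infty=\mathcal W(\Lambda)$.

The Mellin representation of $\zeta_\Lambda$, continued to a neighborhood of $s=0$, reads
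$$
\zeta_\Lambda(s)=\frac s{\Gamma(1+s/2)}\Big(\int_0^\infty\big(e_\Lambda(r)-\mathbf 1_{r\le1}\big)r^{-s}\frac{dr}r-\frac1s\Big).
$$
It gives $\zeta'_\Lambda(0)=2\mathcal W(\Lambda)-\gamma/2=2w_d$. ∎

## Appendix A. Proof of Proposition 2.3

By the Gibbs variational principle, $\mathbb P_{N,\beta}$ minimizes
$$
\Psi_N(\mathbb Q)=\mathbf E_{\mathbb Q}W_N+\frac1{\beta N}\mathrm{Ent}(\mathbb Q\,|\,dx^{\otimes N}).
$$
Put $c_\mu=(\frac1\beta-\frac1{2d})\int\mu\log\mu$. In view of (2.3), the expansion amounts to $\min\Psi_N\to f_\beta+c_\mu$.

### A.1. Independent cells

Partition $M$ into cells $\mathcal C$ for which $n_{\mathcal C}=N\mu(\mathcal C)$ is an integer. Let $\mu_{\mathcal C}$ be the normalized restriction of $\mu$. Independently in each cell, place $n_{\mathcal C}$ points with a symmetric law $\mathbb Q_{\mathcal C}$ whose one-point marginal is $\mu_{\mathcal C}$. Label all the points at random.

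The charge in each cell has mean zero as a measure, so interactions between cells vanish in expectation:
$$
\mathbf E_{\mathbb Q}F_N=\sum_{\mathcal C}\frac12\mathbf E_{\mathbb Q}\iint_{\mathcal C\times\mathcal C,\ x\ne y}g(x-y)\,d\,\mathrm{fluct}_N^{\otimes2}.\tag{A.1}
$$
Stirling's formula, applied to the multinomial probability of the occupation numbers, gives
$$
\mathrm{Ent}(\mathbb Q|dx^{\otimes N})\le N\int\mu\log\mu+\sum_{\mathcal C}\big(\mathrm{Ent}(\mathbb Q_{\mathcal C}|\mu_{\mathcal C}^{\otimes n_{\mathcal C}})+1+\log n_{\mathcal C}\big).\tag{A.2}
$$

A cell with one point contributes at most $\frac12\log\operatorname{diam}\mathcal C$ to (A.1). Any set of mass $q/N$, with $q$ an integer, can be split into such cells as follows. When mass $k/N$ remains, cover $M$ by $k$ balls of radius $Ck^{-1/d}$. One of them contains remaining mass at least $1/N$, from which we take the next cell. These $q$ cells contribute to (A.1) at most
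$$
-\frac q{2d}\log N+Cq\log\frac{eN}q.\tag{A.3}
$$

Taking $q=N$ gives $\min\Psi_N\le C$. The entropy is at least $-CN$, so $\mathbf EW_N\le C$.

By (2.2) and the monotonicity of $p_N$, the expectation $\mathbf E\,p_N(r)$ is bounded for each fixed $r$. By Lemma 2.1 and (2.4), $\mathrm{fluct}_N/N\to0$ weakly, in probability.

### A.2. The lower bound

The bounds on $p_N$ show that the local counts of $X_N^x$ are bounded in $L^2(\mu\otimes\mathbb P_{N,\beta})$. We may thus extract a limit $d\mu(x)\,dP_x$.

Shifting $\kappa(x)$ by $\varepsilon v$ preserves $\mu$, up to a boundary set of vanishing measure. It translates $X_N^x$ by $-L_xv$, up to a vanishing distortion. Hence $P_x$ is stationary for almost every $x$. By (2.7), the $L^2$ bound and the convergence of the empirical measure, its intensity is one. So $P_x\in\mathcal P$.

**Step 1** (Energy). Insert (2.7) into $p_N$, and restrict to pairs at distance at most $K\varepsilon$ that lie away from the patch boundaries. Letting $N\to\infty$ and then $K\to\infty$, Fatou's lemma gives
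$$
\liminf_N\mathbf E\,p_N(r)\ge\int p_{P_x}(r_x)\,d\mu(x).\tag{A.4}
$$
We have $N\int G_{r\varepsilon}(x-y)\,d\mu(y)\to\pi^{d/2}r_x^d$ uniformly in $x$. Therefore
$$
\mathbf E\,e_N(r)=1+\mathbf E\,p_N(r)-\int\pi^{d/2}r_x^d\,d\mu(x)+o(1),
$$
and $\liminf\mathbf E\,e_N(r)\ge e(r)$. A second use of Fatou's lemma, now in $r$, yields
$$
\liminf_N\mathbf EW_N\ge\frac12\int_0^\infty(e(r)-\mathbf 1_{r\le1})\frac{dr}r=\int\mathcal W(P_x)\,d\mu-\frac1{2d}\int\mu\log\mu.\tag{A.5}
$$

**Step 2** (Entropy). Let $\beta<\infty$. The entropy of the unlabeled configuration, relative to the Poisson process of intensity $N\mu$, is $\mathrm{Ent}(\mathbb P_{N,\beta}|\mu^{\otimes N})+O(\log N)$.

In the charts $N^{1/d}\kappa$, consider a grid of cubes of fixed volume $n$. Relative entropy with respect to a Poisson process is superadditive over disjoint sets. Average over shifts of the grid. The $\mu$-average of the entropy in the cube attached to $x$, with boundary cubes discarded, is then at most $n/N$ times the total entropy.

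Apply lower semicontinuity to the joint law of $x$ and the configuration in this cube, and let $n\to\infty$. Since $L_x$ preserves $\mathsf{ent}$, we obtain
$$
\liminf_N\frac1N\mathrm{Ent}(\mathbb P_{N,\beta}|dx^{\otimes N})\ge\int\mathsf{ent}(P_x)\,d\mu+\int\mu\log\mu.\tag{A.6}
$$
In particular, $f_\beta$ is finite.

### A.3. Neutral balls

Let $B\subset\mathbb R^d$ be a ball of integer volume $n$ and radius $\ell$.

**Lemma A.1.** *Let $\mathcal F_\beta(P)<\infty$. Along a sequence $n\to\infty$, there are symmetric laws $\mathbb Q_n$ of $n$-point configurations $X'$ in $B$, with mean density exactly one, such that*
$$
\frac12\int_0^\infty\big(\mathbf E\,Q_r(X'-\mathbf 1_B)-n\mathbf 1_{r\le1}\big)\frac{dr}r\le n\mathcal W(P)+o(n).
$$
*If $\beta<\infty$, their entropy relative to $n$ independent uniform points is at most $n\,\mathsf{ent}(P)+o(n)$.*

Expectations in this subsection refer to $P$ and to the auxiliary randomness.

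*Proof.* **Step 1** (Choosing the volume). Let $X$ be the restriction of the process to $B$, and put $v_n=\mathbf E(\#X-n)^2$. Define
$$
a(r)=\int r^d(1+r|k|)^{-d-1}\,dS_P(k).
$$
Finite energy bounds $\int_{|k|\le1}|k|^{-d}dS_P$. By (2.5) in dimension $d$, it also bounds $\int_{|k|>1}|k|^{-d-1}dS_P$. Hence $\int_1^\infty a(r)\,dr/r<\infty$.

The probability density $\phi_\ell=|\hat{\mathbf 1}_B|^2/((2\pi)^dn)$ is bounded by $C\ell^d(1+\ell|k|)^{-d-1}$. It follows that $v_n\le Cn\,a(\ell)$. It also follows that, for $1\le r\le\ell$,
$$
\frac1n\mathbf E\,Q_r(X-\mathbf 1_B)=\int\hat G_r*\phi_\ell\,dS_P\le Ca(r).\tag{A.7}
$$
For fixed $r$, the left side tends to $e_P(r)$.

The values of $a$ at comparable radii are comparable. Its integrability therefore gives a sequence of integer volumes along which
$$
(1+v_n)\log n=o(n).\tag{A.8}
$$

**Step 2** (Restoring neutrality). Keep a uniformly chosen subset $X^\circ\subset X$ of size $\min(\#X,n-1)$. Put $q=n-\#X^\circ\ge1$.

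The mean density $\varrho$ of $X^\circ$ is at most one. Thus $\nu=(1-\varrho)/\mathbf Eq$ is a probability density on $B$, and $\nu\le1$. Add $q$ independent points of law $\nu$.

The resulting configuration $X'$ has $n$ points and mean density one. The total variation of $X'-X$ has second moment at most $C(1+v_n)$.

**Step 3** (Energy). We treat three ranges of $r$.

*The range $1\le r\le\ell$.* By (A.7) and dominated convergence,
$$
\int_1^\ell\mathbf E\,Q_r(X-\mathbf 1_B)\frac{dr}r=n\int_1^\infty e_P(r)\frac{dr}r+o(n).
$$
The same integral for $X'-X$ is at most $C(1+v_n)\log\ell=o(n)$. By the triangle inequality for this nonnegative quadratic form, the displayed estimate also holds for $X'$.

*The range $r\ge\ell$.* By neutrality, these scales give the quadratic form with kernel $h_\infty((u-v)/\ell)$, where
$$h_\infty=\int_1^\infty(G_r-1)\,\frac{dr}r$$
is smooth. Since $|u-v|\le2\ell$, we may multiply $h_\infty$ by a fixed cutoff. Its Fourier transform then decays rapidly, and (2.5) bounds the contribution by
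$$
\frac C\ell\int_0^\ell\mathbf E\,Q_s(X'-\mathbf 1_B)\,ds\le C(1+v_n)+\frac{Cn}\ell\Big(1+\int_1^\ell a(s)\,ds\Big)=o(n).
$$

*The range $r\le1$.* Put $h_0=\int_0^1G_r\,dr/r$, which is nonnegative and integrable. Since the mean density is one, these scales contribute
$$
\mathbf E\sum_{u\ne v\in X'}h_0(u-v)-\iint_{B\times B}h_0(u-v)\,du\,dv .
$$
The double integral is $n\|h_0\|_1+o(n)$. Pairs of kept points contribute at most $n\int_0^1p_P\,dr/r$. Pairs of added points contribute at most $\|h_0\|_1\mathbf Eq^2$.

Mixed pairs contribute $2\mathbf E[qZ]$, where $Z=\sum_{u\in X^\circ}(h_0*\nu)(u)$. We have $Z\le Cn$ and $\mathbf EZ\le C$, so $\mathbf EZ^2\le Cn$. Thus
$$\mathbf E[qZ]\le C\sqrt{n(1+v_n)}=o(n).$$
Adding the three ranges proves the energy bound.

**Step 4** (Entropy). Condition on $\#X$ and label the points at random. By the chain rule, the average entropy of these conditional laws, relative to independent uniform points, is at most the entropy of $X$ relative to the Poisson process. The latter is $n\,\mathsf{ent}(P)+o(n)$.

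Deleting coordinates does not increase relative entropy. Each added point costs at most $\log n$, because $\nu\le1$. Mixing over $\#X$ and symmetrizing do not increase the entropy either. The total increase is at most $\mathbf Eq\,\log n=o(n)$. ∎

### A.4. The upper bound and conclusion

Fix $\delta>0$, and choose $P$ with $\mathcal F_\beta(P)\le f_\beta+\delta$. Consider volumes from Lemma A.1 that are large enough for its errors, and $1+\log n$, to be at most $\delta n$.

There is a periodic packing of $\mathbb R^d$, of density at least $1-\delta$, by balls with finitely many of these volumes. To construct it, choose sufficiently separated sizes and place the balls from largest to smallest. Each size covers a fixed proportion of the space that remains.

Having fixed the sizes, subdivide the patches into small pieces. We choose them so that, on the piece containing a chosen point $x$,
$$
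\Big|\log\frac{|y-y'|}{\mu(x)^{-1/d}|\kappa_x(y)-\kappa_x(y')|}\Big|\le\delta',\qquad |\log\mu(y)-\log\mu(x)|\le\delta,
$$
where $\delta'n\le\delta$ for every volume $n$ in use.

Transfer the packing and the laws $\mathbb Q_n$ to each piece by the chart $N^{1/d}\kappa_x$, keeping only complete balls. The chart preserves measure, so the mean density in each cell is exactly $N\mu$. By Lemma A.1 and the computation leading to (2.3), a cell of $n$ points contributes to (A.1) at most
$$
n\Big(\mathcal W(P)-\frac\gamma4-\frac{\log N}{2d}-\frac{\log\mu(x)}{2d}+C\delta\Big).
$$
Here the distortion of distances costs at most $C\delta'n^2\le C\delta n$.

For large $N$, the uncovered set has mass $q/N\le2\delta$, with $q$ an integer. Fill it as in (A.3). Together with (A.2), this gives
$$
\limsup_N\min\Psi_N\le f_\beta+c_\mu+C\delta\log(1/\delta).
$$
Let $\delta\to0$ and compare with (A.5) and (A.6). We obtain the expansion, and we find that $P_x$ is a minimizer for almost every $x$.

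Moreover, $\mathbf EW_N$ converges to the right side of (A.5). The nonnegative functions
$$\mathbf E\,e_N(r)-\mathbf 1_{r\le1}+Cr^d\mathbf 1_{r\le1}$$
thus have a pointwise lower limit at least equal to the corresponding function for $e$, and their integrals converge to its integral. They therefore converge in $L^1(dr/r)$, and almost everywhere after a further extraction. This completes the proof of Proposition 2.3. ∎
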